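\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{H\hspace{-3pt}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\step}[1]{\medskip\noindent\underline{\texttt{#1}}\;\;}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Quantum query complexity of expansion testing]{Quantum query complexity of expansion testing via compressed oracles for planted models}
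\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{68Q12, 68Q17, 05C48}
\keywords{Property testing, Expander graphs, Quantum query complexity, Compressed oracles, Non-backtracking walks}

\begin{abstract}
The best known quantum lower bound for testing expansion of a bounded-degree graph on $n$ vertices is about $n^{1/3}$. Known testers approach it only when the acceptance and rejection thresholds are very far apart, and the dependence on the gap has remained open. We determine this dependence for testing near-Ramanujan graphs. For every $d\geq3$, the quantum query exponent for distinguishing near-Ramanujan $d$-regular graphs from graphs that are far from having second eigenvalue at most $\lambda'$ is $1/(2+b)$, where $\lambda'=(d-1)^{(1+b)/2}+(d-1)^{(1-b)/2}$ and $0<b<1$. Every exponent between $1/3$ and $1/2$ therefore occurs. The upper bound extends to all pairs of thresholds. The lower bound also shows that testing vertex expansion with small constant parameters takes $n^{1/3+\Omega(1)}$ quantum queries. Its proof attaches the posterior distribution of a planted labeling to the database of a compressed oracle, and controls this posterior through the Ihara zeta function of the database.
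\end{abstract}

\maketitle

\section{Introduction}
Deciding whether a large graph is an expander after inspecting a small part of it is one of the basic problems of property testing (\cite{GR00,GR02}). We study its quantum query complexity, in the spectral formulation of \cite{GR00}. Fix $d\geq3$ and set $q=d-1$. The input is a simple $d$-regular graph $G$ on $n$ vertices, whose adjacency matrix $A$ has second largest eigenvalue $\lambda_2(G)$. A query $(x,i)$ returns the $i$-th neighbor of $x$, and queries can be made in superposition. A graph is $\epsilon$-far from a class of graphs if more than $\epsilon dn$ edge insertions and deletions are needed to bring it into the class. Given $\lambda\leq\lambda'<d$ and $\epsilon>0$, a tester must, with probability at least $2/3$,
\begin{itemize}
\item accept if $\lambda_2(G)\leq\lambda$, and
\item reject if $G$ is $\epsilon$-far from the $d$-regular graphs with $\lambda_2\leq\lambda'$.
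\end{itemize}
Let $Q_n(\lambda,\lambda',\epsilon)$ be the least number of quantum queries of such a tester. We are interested in the exponent
\[
\mathsf{e}(\lambda,\lambda')=\sup_{\epsilon>0}\;\limsup_{n\to\infty}\frac{\log Q_n(\lambda,\lambda',\epsilon)}{\log n}.
\]
By the Alon--Boppana bound, the smallest meaningful value of $\lambda$ is the Ramanujan value $2\sqrt q$.

Most of the literature uses vertex expansion in place of $\lambda_2$. A graph is an $\alpha$-expander if every set $U$ of at most $n/2$ vertices has at least $\alpha|U|$ neighbors outside $U$. Classically, $\widetilde O(n^{1/2+\mu})$ queries distinguish $\alpha$-expanders from graphs that are far from $\alpha'$-expanders, where $\alpha'$ is of order $\mu\alpha^2$ (\cite{KS11,NS10}; see also \cite{CS10}). The lower bound $\Omega(\sqrt n)$ is due to \cite{GR02}. By means of a noisy parity problem, \cite{CKKMP18} showed that the exponent must exceed $1/2$ when $\alpha'$ is a constant.

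The quantum problem was introduced by Ambainis, Childs and Liu (\cite{ACL11}), who solved the same task with $\widetilde O(n^{1/3+3\mu})$ queries and proved a lower bound $\widetilde\Omega(n^{1/4})$. The dependence on $\alpha$ was later improved using quantum walks and classically grown seed sets (\cite{AS19,Apers20}). Recently Kayal, Sen and Szab\'o (\cite{KSS26}) raised the lower bound to $\widetilde\Omega(n^{1/3})$. This is tight as $\alpha'\to0$. However, the graphs to be rejected in \cite{ACL11,KSS26} are disconnected, so that these lower bounds do not grow as the thresholds get closer. The dependence of the complexity on the gap is listed as an open problem in \cite{KSS26}. In particular, these results leave open whether $\widetilde O(n^{1/3})$ queries suffice for all constant thresholds.

\subsection{Main contributions}
For $2\sqrt q\leq\lambda<\lambda'<d$, define
\begin{equation}\label{def:b}
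b(\lambda,\lambda')=\frac{\arcosh(\lambda'/\lambda)}{\arcosh(d/\lambda)}\in(0,1).
\end{equation}
We prove that for all $d\geq3$ and $2\sqrt q<\lambda<\lambda'<d$,
\begin{equation}\label{eq:main}
\frac1{2+b(2\sqrt q,\lambda')}\;\leq\;\mathsf{e}(\lambda,\lambda')\;\leq\;\frac1{2+b(\lambda,\lambda')}.
\end{equation}
The two sides meet as $\lambda\downarrow2\sqrt q$. Hence (\ref{eq:main}) gives the exact exponent of testing near-Ramanujan graphs, for every degree and every rejection threshold. The exponent decreases continuously from $1/2$ to $1/3$ as $\lambda'$ goes from $2\sqrt q$ to $d$. For instance when $d=10$ the Ramanujan value is $6$, and the exponent at $\lambda'=4\sqrt3$ is $2/5$. For vertex expansion we obtain the lower bound $n^{1/3+\Omega(\alpha')}$. This improves on \cite{KSS26} by a polynomial factor, and shows that the factor $n^{O(\mu)}$ in \cite{ACL11} cannot be removed.

The lower bounds follow from a sharp bound on the quantum complexity of detecting a planted labeling in a signed random graph (Theorem \ref{thm:planted}). We use the compressed oracle method (\cite{Zhandry19,CM26}), in which the random input is replaced by a superposition of small databases. Beyond $n^{1/3}$ queries the database can contain many cycles, and each cycle carries information on the labeling. Our main technical contributions are a comparison theorem in which the error of a query is governed by the posterior correlation matrix of the labeling (Theorem \ref{thm:transfer}), and estimates on non-backtracking walks that control this matrix in the presence of cycles (Proposition \ref{prop:nb}).

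\subsection{Outline}
The tester and the lower bounds are presented in Section \ref{sec:main}. Section \ref{sec:tools} contains the general results on which they rest, and Section \ref{sec:conclusion} discusses what remains open. The proofs are in the appendix.

\subsection{Notations}
All graphs are simple, and logarithms are natural. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_p$ for the $\ell^p$ norm, and $\rho(\cdot)$ for the spectral radius. The all-ones vector is $\one$, and $\one_x$ is the indicator of the vertex $x$. For a vertex set $U$, $A_U$ is the adjacency matrix of the induced subgraph $G[U]$, padded with zeros. We set $(m)_k=m(m-1)\cdots(m-k+1)$, and
\[
\beta(t)=\frac{\log(qt^2)}{\log q}\in(0,1),\qquad q^{-1/2}<t<1.
\]
Since $qt+1/t=2\sqrt q\cosh(\log(t\sqrt q))$, we have
\begin{equation}\label{eq:bbeta}
b(2\sqrt q,\;qt+1/t)=\beta(t).
\end{equation}
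The letter $C$ denotes a constant that may change from line to line. It may depend on the fixed parameters of a statement, but not on the size of the graph or on the number of queries. An event holds with high probability if its probability tends to one as $n\to\infty$.

\section{Testing the second eigenvalue}\label{sec:main}

\subsection{A seeded tester}
As in \cite{Apers20}, we explore a seed set classically and then run a quantum walk from it. Our seed is the boundary term of a truncated resolvent, grown in the manner of the push algorithm of \cite{ACL06}. Fix $0<a<b(\lambda,\lambda')$. By (\ref{def:b}) we can choose $\bar\lambda\in(\lambda,d)$ and $z,z_1$ such that
\begin{equation}\label{eq:param}
\zeta:=\bar\lambda\cosh\left(a\arcosh(d/\bar\lambda)\right)<z<z_1<\lambda'.
\end{equation}
Set $p=2/(1+a)$ and $k=n^{1/(2+a)}$.

We use the following standard \emph{spectral test}. Given a known vector $w\neq0$ and a level $\omega\geq n^{-1/2}$, it makes $\widetilde O(1/\omega)$ queries. Except with probability $1/n$, it accepts if $w$ is a combination of eigenvectors of $A$ with eigenvalues at most $\lambda$, and it rejects if the projection of $w$ on the eigenvalues at least $z_1$ has norm at least $\omega\|w\|$. Indeed, $O(d)$ queries implement a block encoding of $A/d$. There is a polynomial $P$ of degree $O(\log n)$ with $|P|\leq1/2$ on $[-1,1]$, $|P|\leq1/n$ on $[-1,\lambda/d]$, and $P\geq1/4$ on $[z_1/d,1]$. It can be applied to the block encoding with $O(\log n)$ queries (\cite{GSLW19}). Amplitude estimation (\cite{BHMT02}) then gives $\|P(A/d)w\|/\|w\|$ to within $\omega/16$. Preparing $w$ costs no query.

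\begin{algorithm}[Seeded tester]\label{algo}
Repeat the following steps $\lceil\log n\rceil$ times, and accept if no step rejects.
\begin{enumerate}
\item Draw a uniformly random vertex $x$, and set $U=\{x\}$.
\item Read the neighbors of the newest vertex of $U$. If $\|A_U\|>\bar\lambda$, reject. Otherwise compute
\[
g_U=(zI-A_U)^{-1}\one_x,\qquad v_U=(A-A_U)g_U.
\]
If $v_U(y)>k^{-1/p}$ for some $y$, add one such $y$ to $U$ and repeat this step.
\item For $1\leq j\leq\log^2n$, let $v_j=(A-A_U)A_U^{j-1}\one_x$, and let $w_j$ be the projection of $v_j$ on $\one^\perp$. If $w_j\neq0$, run the spectral test on $w_j$ at level $1/(k\log n)$, and reject if it rejects.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:upper}
Let $2\sqrt q\leq\lambda<\lambda'<d$, $0<a<b(\lambda,\lambda')$ and $\epsilon>0$. For all large $n$, Algorithm \ref{algo} is a tester with parameters $(\lambda,\lambda',\epsilon)$, and it makes $\widetilde O(n^{1/(2+a)})$ queries.
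\end{theorem}
\begin{proof}
See Section \ref{sec:proof:upper}.
\end{proof}

\subsection{A planted model}
Our hard instances are a version of the noisy parity instances of \cite{CKKMP18}. Let $V$ be the union of $d+1$ disjoint classes of size $m$. Join every two classes by a uniformly random perfect matching, independently. This gives a $d$-regular \emph{base graph}, which is a random $m$-lift of $K_{d+1}$. Draw a labeling $\sigma\in\{\pm1\}^V$ uniformly. Given the base graph and $\sigma$, give the edges independent signs, the edge $xy$ receiving $s\in\{\pm1\}$ with probability
\begin{equation}\label{eq:signs}
p_\sigma(xy,s)=\frac{1+\theta s\sigma_x\sigma_y}2 .
\end{equation}
We write $\PP_\theta$ for the resulting law. Under $\PP_0$ the signs are uniform.

A \emph{port} is a pair $h=(x,j)$, where $x\in V$ and $j$ is a class not containing $x$. A query to $h$ returns the signed edge that joins $x$ to the class $j$.

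\begin{theorem}\label{thm:planted}
Let $q^{-1/2}<\theta<1$. There exists $C=C(d,\theta)$ such that for all $m\geq2$, every quantum algorithm that makes $T$ queries to the ports satisfies
\[
\left|\PP_\theta(\mathrm{accept})-\PP_0(\mathrm{accept})\right|\leq C\sqrt{\frac{T^{2+\beta(\theta)}\log^3m}{m}}.
\]
\end{theorem}
\begin{proof}
See Section \ref{sec:proof:planted}.
\end{proof}

The signed graph defines a $d$-regular graph $G$ on $V\times\{\pm1\}$, its $2$-lift, in which $(x,u)$ is adjacent to $(y,us)$ for each signed edge $(xy,s)$. It has $n=2(d+1)m$ vertices. Listing neighbors in the order of their classes, a query to $G$ is a query to a port.

\begin{proposition}\label{prop:spectra}
Under $\PP_0$, with high probability all eigenvalues of $G$ except the largest are at most $2\sqrt q+o(1)$ in absolute value. If $q^{-1/2}<\theta<1$ and $\lambda'<q\theta+1/\theta$, then there exists $\epsilon>0$ such that under $\PP_\theta$, with high probability $G$ is $\epsilon$-far from the $d$-regular graphs with $\lambda_2\leq\lambda'$.
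\end{proposition}
\begin{proof}
See Section \ref{sec:proof:spectra}.
\end{proof}

\begin{remark}
The condition $q\theta^2>1$ is the Kesten--Stigum condition. By Proposition \ref{prop:spectra}, Theorem \ref{thm:upper} and (\ref{eq:bbeta}), $n^{1/(2+\beta(\theta))+o(1)}$ queries suffice to distinguish $\PP_\theta$ from $\PP_0$. The exponent in Theorem \ref{thm:planted} is therefore exact for every $\theta$ in this range.
\end{remark}

\subsection{Consequences for testing}
The first part of the next result, together with Theorem \ref{thm:upper}, gives (\ref{eq:main}).

\begin{corollary}\label{coro}
The following hold as $n\to\infty$ along the multiples of $2(d+1)$.
\begin{enumerate}
\item Let $2\sqrt q<\lambda\leq\lambda'<d$ and $\delta>0$. There exists $\epsilon>0$ such that
\[
Q_n(\lambda,\lambda',\epsilon)=\Omega\left(n^{\frac1{2+b(2\sqrt q,\lambda')}-\delta}\right).
\]
\item Let $0<\alpha'\leq\alpha\leq(d-2\sqrt q)/(4d)$ and $0<\epsilon\leq\alpha'/(5d)$. Distinguishing $d$-regular $\alpha$-expanders from $d$-regular graphs that are $\epsilon$-far from all $\alpha'$-expanders takes
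\[
\Omega\left(n^{\frac13+\frac{\alpha'}{5d\log q}}\right)
\]
quantum queries.
\item Let $1/2+\sqrt q/d<c_0<c_1<1$. Deciding whether the maximum cut of a $d$-regular graph contains at least a fraction $c_1$, or at most a fraction $c_0$, of the edges takes at least $n^{1/(2+\beta(2c_1-1))-o(1)}$ quantum queries.
\end{enumerate}
\end{corollary}
\begin{proof}
See Section \ref{sec:proof:coro}.
\end{proof}

\begin{remark}
Bipartiteness can be tested with $\widetilde O(n^{1/3})$ quantum queries (\cite{ACL11}). Part (3) shows that the exponent is strictly larger if graphs within a small constant distance of bipartite must also be accepted.
\end{remark}

\section{Planted oracles, non-backtracking walks, and spectral gaps}\label{sec:tools}
This section collects the general results used in the proofs. Theorem \ref{thm:planted} is obtained by combining Theorem \ref{thm:transfer} and Proposition \ref{prop:nb}. The soundness of Algorithm \ref{algo} relies on Proposition \ref{prop:repair}.

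\subsection{Compressed oracles for planted models}\label{sec:compressed}
We allow the following general form of query. Controlled on a register that holds a port $h$, the oracle applies to the other registers of the algorithm a unitary $\mathsf{U}_{h,e}$ that depends on the signed edge $e$ at $h$. This covers controlled and inverse queries.

A \emph{database} $D$ is a set of signed edges that forms a partial matching between every two classes. Let $\mathcal K$ be the Hilbert space with orthonormal basis $\{\ket D\}$. A port is \emph{free} in $D$ if $D$ has no edge at it. For $h$ free in $D$, let $\mathcal E(D,h)$ be the set of signed edges $e$ at $h$ such that $D+e$ is a database. It has $2L$ elements, where $L\geq m-|D|$ is the number of available endpoints. For fixed $h$, the \emph{blocks}
\[
\mathcal B(D,h)=\mathrm{span}\left(\ket D,\;\ket{D+e}:e\in\mathcal E(D,h)\right),\qquad h\mbox{ free in }D,
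\]
form an orthogonal decomposition of $\mathcal K$.

Let $p$ assign to every possible edge a positive probability distribution on its sign. Let $\sR_h^p$ be the reflection that acts on $\mathcal B(D,h)$ as
\begin{equation}\label{def:R}
I-rr^*,\qquad r=\ket D-\sum_{e\in\mathcal E(D,h)}\sqrt{p(e)/L}\;\ket{D+e}.
\end{equation}
The lookup $\sL_h$ applies $\mathsf U_{h,e}$ if the database has the edge $e$ at $h$, and does nothing if $h$ is free. In the \emph{compressed experiment}, the database starts in $\ket\emptyset$ and a query to $h$ is answered by $\sR_h^p\sL_h\sR_h^p$. This operator preserves the blocks, so after $T$ queries the database has at most $T$ edges. In the \emph{real experiment}, the base graph is random as above and the signs are drawn independently from $p$.

\begin{lemma}\label{lem:sound}
For an algorithm with $T\leq\sqrt m$ queries, the acceptance probabilities in the real and compressed experiments differ by at most $CT/\sqrt m$, where $C$ depends only on $d$.
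\end{lemma}
\begin{proof}
See Section \ref{sec:proof:sound}.
\end{proof}

Without signs, Lemma \ref{lem:sound} is the soundness theorem of Carolan and Majenz for the compressed permutation oracle (\cite{CM26}), which builds on \cite{Rosmanis21}. We include a proof because we need the signed version. It uses their levels and cancellation identities, with direct counting in place of representation theory.

For a database $D$, we define the posterior distribution of the labeling, and its correlation matrix, by
\[
\pi_D(\sigma)\propto\prod_{e\in D}p_\sigma(e),\qquad K_D(x,y)=\sum_\sigma\pi_D(\sigma)\sigma_x\sigma_y,\quad x,y\in V.
\]
The norm of $K_D$ can be large for some databases. We only need to bound it on the support of a slowly varying cutoff.

\begin{assumption}\label{H}
There is a function $\phi$ from databases to $[0,1]$, non-increasing under inclusion and with $\phi(\emptyset)=1$, such that for all $D$ with $|D|\leq T$ and $\phi(D)>0$, and all $h$ free in $D$,
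\[
\frac{\|K_D\|}m\leq\varrho^2,\qquad\frac1{2L}\sum_{e\in\mathcal E(D,h)}\left(\phi(D)-\phi(D+e)\right)^2\leq\varrho^2 .
\]
\end{assumption}

\begin{theorem}\label{thm:transfer}
Let $0<\theta<1$, $T\leq\sqrt m$ and $\varrho>0$, and assume H\ref{H}. Then every algorithm with $T$ queries satisfies
\[
\left|\PP_\theta(\mathrm{accept})-\PP_0(\mathrm{accept})\right|\leq C(d,\theta)\,T\varrho .
\]
\end{theorem}
\begin{proof}
See Section \ref{sec:proof:transfer}.
\end{proof}

\begin{remark}
The proof compares the two experiments through a map on the oracle register that almost commutes with the queries. This general strategy underlies the adversary method and the transfer operators of Belovs; see \cite{CGZ26} for an account and an application to planted triangles. Our map is $\ket D\mapsto\phi(D)\ket D\otimes\sqrt{\pi_D}$.
\end{remark}

\subsection{Non-backtracking walks in small graphs}
Let $F$ be a finite graph. A \emph{dart} is an oriented edge, and $\bar e$ is the reversal of the dart $e$. We write $e\to f$ if $f$ starts where $e$ ends and $f\neq\bar e$. The non-backtracking matrix $B$ is the $0/1$ matrix of this relation. Let $A^{(\ell)}(x,y)$ be the number of non-backtracking walks of length $\ell$ from $x$ to $y$, and set
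\[
N_t=\sum_{\ell\geq0}t^\ell A^{(\ell)},\qquad Z_F(t)=\sum_{\ell\geq1}\frac{t^\ell}{\ell}\Tr B^\ell,\qquad\Psi_F(t)=\sum_{\ell\geq1}t^\ell\Tr B^\ell .
\]
If $t\rho(B)<1$ then $Z_F(t)=-\log\det(I-tB)$, the logarithm of the Ihara zeta function. By the Perron--Frobenius theorem it tends to infinity as $t\rho(B)\uparrow1$. Hence $Z_F$ is continuous with values in $[0,\infty]$, and it is finite exactly when $t\rho(B)<1$.

\begin{proposition}\label{prop:nb}
Let $F$ have maximum degree at most $d$ and at most $T$ edges, where $T\geq1$. Let $t\in(q^{-1/2},1)$ be such that $Z_F(t)<\infty$. Then for $0<t'<t$,
\begin{equation}\label{eq:nb1}
\|N_{t'}\|\leq\frac{CT^{\beta(t)}}{1-t'/t},
\end{equation}
and for every vertex $x$,
\begin{equation}\label{eq:nb2}
\sum_{y}\min\left(1,\;Z_{F+xy}(t)-Z_F(t)\right)^2\leq CT^{\beta(t)}\left(1+\Psi_F(t)\right)^2,
\end{equation}
where the sum is over the vertices $y\neq x$ not adjacent to $x$. The constant $C=C(d,t)$ is bounded for $t$ in compact subsets of $(q^{-1/2},1)$.
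\end{proposition}
\begin{proof}
See Section \ref{sec:proof:nb}.
\end{proof}

\subsection{Spectral gaps outside a small set}
A tester cannot see a small set of vertices. It is therefore natural to work with an expansion property that ignores small sets, as is done for Markov chains in \cite{LS93,Atchade21}. The next result turns such a property into a true spectral gap by changing few edges. A passage through Cheeger's inequality would lose too much for (\ref{eq:main}), whereas here the loss is arbitrarily small. Related edge switchings are used in \cite{Paredes21,AW23}.

\begin{proposition}\label{prop:repair}
Let $2\sqrt q\leq z_0<\lambda'$ and $\epsilon>0$. There exists $\gamma>0$ such that the following holds for all large $n$. Let $G$ be $d$-regular on $n$ vertices, and let $S$ be a set of at most $\gamma n$ vertices such that
\begin{equation}\label{eq:offS}
\ip f{Af}\leq z_0\|f\|^2+\frac dn\ip f\one^2\qquad\mbox{for all real $f$ vanishing on $S$}.
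\end{equation}
Then at most $\epsilon dn$ edge changes turn $G$ into a $d$-regular graph with $\lambda_2\leq\lambda'$.
\end{proposition}
\begin{proof}
See Section \ref{sec:proof:repair}.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}
We have shown that the quantum query exponent of expansion testing depends on the thresholds, and we have computed it when the graphs to be accepted are near-Ramanujan. The same quantity appears in both bounds. A classically explored set of size $T$ can raise the squared overlap with a hidden eigenvector from $1/n$ to about $T^b/n$. The posterior correlation matrix of a typical database of size $T$ has norm at most about $T^b$. In both cases the balance is $T^2\cdot T^b=n$.

Two limitations should be noted. For a fixed $\lambda$ away from $2\sqrt q$ the two sides of (\ref{eq:main}) differ, and we do not know the exponent there. Also, we have treated $\epsilon$ as a sufficiently small constant, and have not studied the dependence on $\epsilon$ or the subpolynomial factors.

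\appendix

\section{Proof of Theorem \ref{thm:planted}}\label{sec:proof:planted}
We may assume that $m$ is large and that $1\leq T\leq\sqrt m$, since otherwise the bound is trivial. Write $b=\beta(\theta)$. By Theorem \ref{thm:transfer}, it suffices to verify H\ref{H} with $\varrho^2=CT^b\log^3m/m$. We apply the notations of Proposition \ref{prop:nb} to the unsigned graph of a database.

Set $\kappa=1/\log m$ and $t_s=\theta e^{2\kappa-s}$ for $s\geq0$. For $0\leq s\leq2\kappa$, the numbers $t_s$ stay in a fixed compact subset of $(q^{-1/2},1)$, and $T^{\beta(t_s)}\leq CT^b$. The function $s\mapsto Z_D(t_s)$ is continuous, non-increasing, and tends to $0$. Hence there is a unique $g(D)\geq0$ such that
\[
Z_D\left(t_{g(D)}\right)=g(D).
\]
Adding edges can only increase $Z_D$. So $g$ is non-decreasing under inclusion, and $g(\emptyset)=0$. We take
\[
\phi(D)=\max\left(0,\;1-g(D)/\kappa\right).
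\]
Fix $D$ with $|D|\leq T$ and $\phi(D)>0$, and write $g=g(D)<\kappa$.

\step{The correlation matrix}
The posterior $\pi_D$ is an Ising model with couplings $Js_e$, where $s_e$ is the sign of $e$ and $\tanh J=\theta$. Let $K_D^+$ be its correlation matrix when all signs are replaced by $+1$. Then, entrywise,
\[
|K_D|\leq K_D^+\leq N_\theta .
\]
The first inequality is Ginibre's (\cite{Ginibre70}). Indeed, writing the labeling of the signed model as $\sigma\tau$, the quantity $K_D^+(x,y)\pm K_D(x,y)$ is a positive multiple of
\[
\sum_\tau(1\pm\tau_x\tau_y)\sum_\sigma\sigma_x\sigma_y\exp\Big(J\sum_{uv\in D}(1+s_{uv}\tau_u\tau_v)\sigma_u\sigma_v\Big),
\]
and each inner sum is non-negative, as one sees by expanding the exponential. The second inequality follows from Fisher's bound (\cite{Fisher67}), according to which $K_D^+(x,y)$ is at most the sum of $\theta^{\mathrm{length}}$ over the self-avoiding walks from $x$ to $y$. Since $Z_D(t_g)<\infty$ and $\theta/t_g\leq e^{-\kappa}$, (\ref{eq:nb1}) gives
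\[
\|K_D\|\leq\|N_\theta\|\leq CT^b\log m.
\]

\step{The increments of the cutoff}
Let $h=(x,j)$ be free in $D$. Fix $0<\eta\leq\kappa$, and set $t=t_{g+\eta}$ and $\Psi=\Psi_D(t)$. The derivative of $s\mapsto Z_D(t_s)$ is $-\Psi_D(t_s)$, which is at most $-\Psi$ on $[g,g+\eta]$. Therefore
\begin{equation}\label{eq:drop}
0\leq Z_D(t)\leq g-\eta\Psi .
\end{equation}
In particular $\eta(1+\Psi)\leq2\kappa\leq1$. If $e\in\mathcal E(D,h)$ satisfies $g(D+e)>g+\eta$, then $Z_{D+e}(t)\geq g(D+e)>g+\eta$, and (\ref{eq:drop}) yields
\[
Z_{D+e}(t)-Z_D(t)>\eta(1+\Psi).
\]
By (\ref{eq:nb2}), the number of such $e$ is at most $CT^b/\eta^2$: the factors $1+\Psi$ cancel. Since $L\geq m/2$, integrating over $\eta$ gives
\begin{multline*}
\frac1{2L}\sum_{e\in\mathcal E(D,h)}\min\left(\kappa,\;g(D+e)-g\right)^2\\
\leq\int_0^\kappa2\eta\min\left(1,\frac{CT^b}{m\eta^2}\right)\mathrm{d}\eta\leq\frac{CT^b\log m}m ,
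\end{multline*}
where we split the integral at $m^{-1/2}$. Finally, $0\leq\phi(D)-\phi(D+e)\leq\kappa^{-1}\min(\kappa,g(D+e)-g)$. This establishes H\ref{H}. \qed

\section{Proof of Theorem \ref{thm:upper}}\label{sec:proof:upper}
The vector $g_U$ is non-negative and supported on $U$. The vector $v_U$ is the restriction of $Ag_U$ to the complement of $U$. We claim that whenever $\|A_U\|\leq\bar\lambda$,
\begin{equation}\label{claim:lp}
\|g_U\|_p\leq\frac1{z-\zeta}.
\end{equation}
We first derive the theorem from this claim.

\step{Cost and completeness}
By the Neumann series, $g_U$ increases with $U$. If $y\in U$ was added to an earlier set $U'$, then $zg_U(y)=(Ag_U)(y)\geq v_{U'}(y)>k^{-1/p}$. So by (\ref{claim:lp}), every set that passes the norm check has at most $Ck$ vertices, and Step (2) makes $O(k)$ queries. Step (3) makes $\widetilde O(k)$ queries. If $\lambda_2(G)\leq\lambda$, then $\|A_U\|\leq\lambda+d|U|/n\leq\bar\lambda$ for $|U|\leq Ck+1$ and $n$ large, so Step (2) never rejects. Since $w_j\perp\one$, with high probability Step (3) does not reject either.

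\step{Soundness}
Let $G$ be $\epsilon$-far from the $d$-regular graphs with $\lambda_2\leq\lambda'$. Let $\Pi$ be the projection on the span of the eigenvectors in $\one^\perp$ with eigenvalues at least $z_1$. Choose $c>0$ such that $z_0:=z_1+dc<\lambda'$, and set
\[
S=\{x:\;\|\Pi\one_x\|^2\geq c/n\}.
\]
If $f$ vanishes on $S$, then $\|\Pi f\|\leq\sqrt{c/n}\,\|f\|_1\leq\sqrt c\,\|f\|$. Since
\[
\ip f{Af}\leq z_1\|f\|^2+d\|\Pi f\|^2+\frac dn\ip f\one^2,
\]
(\ref{eq:offS}) holds. Proposition \ref{prop:repair} then implies that $|S|>\gamma n$. So with high probability some round starts from a vertex $x\in S$. Suppose that this round reaches Step (3). We have $\|v_U\|_\infty\leq k^{-1/p}$ and $\|v_U\|_p\leq d\|g_U\|_p\leq C$, so that
\[
\|v_U\|^2\leq\|v_U\|_\infty^{2-p}\|v_U\|_p^p\leq Ck^{-a}.
\]
The vectors $v_j$ are non-negative and $v_U=\sum_{j\geq1}z^{-j}v_j$. Hence $\|v_j\|\leq Cz^jk^{-a/2}$.

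By definition $AA_U^{j-1}\one_x=A_U^j\one_x+v_j$. On the range of $\Pi$, the matrix $A$ has an inverse of norm at most $1/z_1$, and $\|A_U\|<z_1$. Telescoping therefore gives $\Pi\one_x=\sum_{j\geq1}A^{-j}\Pi v_j$, and
\[
\sqrt{c/n}\leq Ck^{-a/2}\sum_{j\geq1:\;v_j\neq0}\left(\frac z{z_1}\right)^j\frac{\|\Pi v_j\|}{\|v_j\|}.
\]
The terms with $j>\log^2n$ contribute $o(n^{-1/2})$. As $\sqrt{k^a/n}=1/k$, there is $j\leq\log^2n$ with $\|\Pi v_j\|\geq\|v_j\|/(Ck)>0$. Since $\Pi w_j=\Pi v_j$ and $\|w_j\|\leq\|v_j\|$, the spectral test rejects $w_j$ with high probability.

\step{Proof of (\ref{claim:lp})}
We use an inequality of Stroock--Varopoulos type. Let $\varphi(u)=\cosh(a\arcosh u)$ for $u\geq1$. At $u=\cosh s$ its derivative is $a\sinh(as)/\sinh s$, which is positive and decreasing in $s$. So $\varphi$ is concave, and lies below its tangent $c_0+c_1u$ at $u=d/\bar\lambda$. Here $c_1>0$, and $c_0\geq0$ because $a\tanh(as)\leq\tanh s$. For $u,v>0$, set $s=(p/2)\log(u/v)$. Since $a=2/p-1$,
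\[
u^{p-1}v+uv^{p-1}=2(uv)^{p/2}\cosh(as)\leq2c_0(uv)^{p/2}+c_1(u^p+v^p).
\]
By continuity the inequality between the outer terms holds for $u,v\geq0$. Write $g=g_U$, with powers taken entrywise. Summing over the edges of $G[U]$,
\[
\ip{g^{p-1}}{A_Ug}\leq c_0\ip{g^{p/2}}{A_Ug^{p/2}}+c_1d\|g\|_p^p\leq(c_0\bar\lambda+c_1d)\|g\|_p^p=\zeta\|g\|_p^p .
\]
Hence $(z-\zeta)\|g\|_p^p\leq\ip{g^{p-1}}{(zI-A_U)g}=g(x)^{p-1}\leq\|g\|_p^{p-1}$, which is (\ref{claim:lp}). \qed

\section{Proof of Proposition \ref{prop:spectra} and Corollary \ref{coro}}

\subsection{Proof of Proposition \ref{prop:spectra}}\label{sec:proof:spectra}
The spectrum of $G$ is the union of the spectra of the base graph and of its signed adjacency matrix. By \cite{Bordenave20}, with high probability the eigenvalues of a random lift of a fixed $d$-regular graph, other than the inherited ones, are at most $2\sqrt q+o(1)$ in absolute value. Here the inherited eigenvalues are $d$ (once) and $-1$. Also, for some $c>0$, with high probability every ball of radius $c\log m$ in the base graph contains at most one cycle (a standard first moment bound, see \cite{Bordenave20}). By \cite{MOP20}, if this property holds in a $d$-regular graph at a radius much larger than $(\log\log n)^2$, then with high probability a uniform signing has spectral radius at most $2\sqrt q+o(1)$. This proves the first statement.

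For the second, set $\tau(x,u)=u\sigma_x$ and $\xi_{xy}=s_{xy}\sigma_x\sigma_y$. Given the base graph, the $\xi_e$ are independent signs with mean $\theta$. The product of the values of $\tau$ at the two ends of a lift of $e$ is $\xi_e$. Let $f_r=A^{(r)}\tau$, where the walks are counted in $G$. Then
\[
f_r(x,u)=\tau(x,u)X_r(x),
\]
where $X_r(x)$ is the sum of $\prod_e\xi_e$ over the non-backtracking walks of length $r$ from $x$ in the base graph. Thus $f_r\perp\one$ and $\|f_r\|_\infty\leq d^r$. For $r\geq2$ we have $Af_r=f_{r+1}+qf_{r-1}$.

Fix $r\geq2$. With high probability, the ball of radius $r+1$ is a tree around all but $o(m)$ base vertices. Given the base graph, an average over $x$ of bounded functions of the $\xi_e$ in these balls has variance $O(1/m)$. Hence, in probability,
\[
\frac{\|f_r\|^2}n\to\EE X_r^2,\qquad\frac{\ip{f_r}{Af_r}}n\to\EE\left[X_r(X_{r+1}+qX_{r-1})\right],
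\]
where $X_r$ now refers to the root of the $d$-regular tree. On the tree, $X_r/(dq^{r-1}\theta^r)$ is a martingale with mean one, whose $r$-th increment has variance at most $C(q\theta^2)^{-r}$. It therefore converges in $L^2$, and the ratio of the second limit above to the first tends to $q\theta+1/\theta$ as $r\to\infty$. So for some $r$ and $c>0$, with high probability
\[
\ip{f_r}{Af_r}\geq\lambda'\|f_r\|^2+cn.
\]
Changing $\epsilon dn$ edges changes the left side by at most $2\epsilon d^{2r+1}n$. For $\epsilon<c/(2d^{2r+1})$, every $d$-regular graph so obtained has $\lambda_2>\lambda'$. \qed

\subsection{Proof of Corollary \ref{coro}}\label{sec:proof:coro}
In each case we choose $\theta$ such that an algorithm for the problem distinguishes $\PP_\theta$ from $\PP_0$ with advantage $1/3-o(1)$. By Theorem \ref{thm:planted}, it must then make $\Omega((n/\log^3n)^{1/(2+\beta(\theta))})$ queries.

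For (1), take $\theta$ slightly above the solution of $qt+1/t=\lambda'$ in $(q^{-1/2},1)$, and use Proposition \ref{prop:spectra} and (\ref{eq:bbeta}).

For (2), a $d$-regular graph is a $(d-\lambda_2)/(2d)$-expander. So under $\PP_0$, with high probability $G$ is an $\alpha$-expander. Take $\theta=1-\alpha'/d>q^{-1/2}$. Under $\PP_\theta$ the set $\{\tau=1\}$ has $n/2$ vertices, and with high probability $(\alpha'/4+o(1))n$ edges leave it. In an $\alpha'$-expander at least $\alpha'n/2$ edges leave it. So $G$ is $\epsilon$-far from all $\alpha'$-expanders. It remains to note that
\[
\frac1{2+\beta(\theta)}-\frac13\geq\frac{1-\beta(\theta)}9\geq\frac{2\alpha'}{9d\log q}>\frac{\alpha'}{5d\log q}.
\]

For (3), take $\theta$ slightly above $2c_1-1$, which exceeds $2\sqrt q/d>q^{-1/2}$, and reverse all the signs before forming $G$. This does not change $\PP_0$, under which the bound on the smallest eigenvalue shows that every cut has at most a fraction $1/2+\sqrt q/d+o(1)$ of the edges. Under $\PP_\theta$, the cut defined by $\tau$ has a fraction $(1+\theta)/2+o(1)$ of the edges. \qed

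\section{Proof of the results of Section \ref{sec:tools}}

\subsection{Proof of Theorem \ref{thm:transfer}}\label{sec:proof:transfer}
Since $\|K_\emptyset\|=1$, we have $\varrho\geq m^{-1/2}$. We may therefore assume that $m$ is large. By Lemma \ref{lem:sound}, applied to $p=1/2$ and to each $p_\sigma$, it suffices to compare the compressed experiments.

Write $\sR_h$ for the reflection (\ref{def:R}) with $p=1/2$. The average over $\sigma$ of the compressed experiments for $p_\sigma$ is a single experiment on $\mathcal K\otimes\ell^2(\{\pm1\}^V)$. It starts from $\ket\emptyset\otimes\sqrt{\pi_\emptyset}$ and uses the reflections $\widehat\sR_h=\bigoplus_\sigma\sR_h^{p_\sigma}$. Define an isometry $W$ by $W\ket D=\ket D\otimes\sqrt{\pi_D}$, and set $\Gamma=W\phi$, where $\phi$ acts diagonally. We claim that on the sum of the blocks $\mathcal B(D,h)$ with $|D|\leq T$,
\begin{equation}\label{claim:inter}
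\|\widehat\sR_h\Gamma-\Gamma\sR_h\|\leq C\varrho .
\end{equation}
The map $\Gamma$ sends the initial state of the first experiment to that of the second, and it commutes with the lookups and with the operations of the algorithm. So by (\ref{claim:inter}), the final states satisfy $\|\widehat\psi-\Gamma\psi\|\leq CT\varrho$. Let $P$ be the projection on either outcome. As $\Gamma$ is a contraction that commutes with $P$, we get $\|P\widehat\psi\|\leq\|P\psi\|+CT\varrho$. Applying this to both outcomes proves the theorem.

\step{Proof of (\ref{claim:inter})}
Different blocks have orthogonal images, so it suffices to consider one block $\mathcal B(D,h)$, with $h=(x,j)$. If $\phi(D)=0$, then $\phi$ vanishes on the block and there is nothing to prove. Otherwise we write
\[
\widehat\sR_h\Gamma-\Gamma\sR_h=(\widehat\sR_hW-W\sR_h)\phi+W[\sR_h,\phi].
\]
Let $r$ and $r_\sigma$ be the vectors (\ref{def:R}) for $p=1/2$ and $p=p_\sigma$. Both have norm $\sqrt2$. By H\ref{H},
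\[
\|[\sR_h,\phi]\|=\|[rr^*,\phi-\phi(D)]\|\leq2\sqrt2\,\|(\phi-\phi(D))r\|\leq2\sqrt2\,\varrho .
\]

For the other term, let $\EE$ denote expectation under $\pi_D$. For $e=(xy,s)\in\mathcal E(D,h)$, set
\[
\ell_e(\sigma)=1+\theta s\sigma_x\sigma_y,\qquad\bar\ell_e=\EE\ell_e=1+\theta sK_D(x,y)\geq1-\theta .
\]
Then $\pi_{D+e}=\pi_D\ell_e/\bar\ell_e$. Let $W_\sigma$ be the diagonal operator that fixes $\ket D$ and multiplies $\ket{D+e}$ by $(\ell_e(\sigma)/\bar\ell_e)^{1/2}$. For a unit vector $v$ in the block, the $\sigma$-component of $(\widehat\sR_hW-W\sR_h)v$ is $\sqrt{\pi_D(\sigma)}$ times
\begin{equation}\label{eq:twoterms}
(W_\sigma r-r_\sigma)\ip rv+r_\sigma\left(\ip rv-\ip{r_\sigma}{W_\sigma v}\right).
\end{equation}
Since $K_D$ is positive semidefinite with unit diagonal, $\sum_yK_D(x,y)^2\leq\|K_D\|$. Hence
\begin{equation}\label{eq:hell}
\EE\|W_\sigma r-r_\sigma\|^2=\frac1{2L}\sum_e\left(1-\bar\ell_e^{\,1/2}\right)^2\leq\frac{\|K_D\|}L .
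\end{equation}
Let $v_e$ be the coordinate of $v$ on $\ket{D+e}$. Then
\[
\ip rv-\ip{r_\sigma}{W_\sigma v}=\frac1{\sqrt{2L}}\sum_ev_e\left(\frac{\ell_e(\sigma)}{\bar\ell_e^{\,1/2}}-1\right).
\]
The mean of this random variable is $(2L)^{-1/2}\sum_ev_e(\bar\ell_e^{\,1/2}-1)$. By (\ref{eq:hell}) and the Cauchy--Schwarz inequality, its squared modulus is at most $\|K_D\|/L$. Up to an additive constant, the variable equals
\[
\frac{\theta\sigma_x}{\sqrt{2L}}\sum_ya_y\sigma_y,\qquad\mbox{where}\quad a_y=\sum_{s=\pm1}\frac{s\,v_{(xy,s)}}{\bar\ell_{(xy,s)}^{\,1/2}},\quad\|a\|^2\leq\frac2{1-\theta}.
\]
So its variance is at most $\ip a{K_Da}/(2L)\leq\|K_D\|/((1-\theta)L)$. It follows that the mean squared norm of (\ref{eq:twoterms}) is at most $C\|K_D\|/L\leq C\varrho^2$. This proves (\ref{claim:inter}). \qed

\subsection{Proof of Proposition \ref{prop:nb}}\label{sec:proof:nb}
Write $\beta=\beta(t)$, $\Psi=\Psi_F(t)$ and $\nu_i=\min(q^i,T)$. Summing geometric series on both sides of $i=\log T/\log q$ gives
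\begin{equation}\label{eq:geom}
\sum_{i\geq0}t^i\sqrt{\nu_i}\leq CT^{\beta/2}.
\end{equation}

\step{A decomposition of the walks}
Since $t\rho(B)<1$, the vector $u=(I-tB)^{-1}\one$ is positive, and $tBu\leq u$. Set $r(e)=u(e)/u(\bar e)$, and call a dart \emph{heavy} if $r(e)>1/t$. If $f\neq f'$ leave the same vertex, then $\bar f\to f'$ and $\bar f'\to f$. So $u(\bar f)\geq tu(f')$ and $u(\bar f')\geq tu(f)$, which gives $r(f)r(f')\leq t^{-2}$. Hence at most one heavy dart leaves each vertex.

Let $H$ be the $0/1$ matrix, indexed by vertices, of the heavy darts. Each row of $H^i$ has at most one non-zero entry, equal to one. A dart and its reversal cannot both be heavy, so heavy walks do not backtrack. Since $F$ has at most $2T$ non-isolated vertices, the column sums of $H^i$ are at most $2\nu_i$. Thus $\|H^i\|\leq\sqrt{2\nu_i}$.

Let $M_0=I$. For $k\geq1$, let $M_k(x,y)$ count the non-backtracking walks of length $k$ from $x$ to $y$ whose first dart has $r\leq1/t$ and whose last dart has $r\geq t$. From any non-backtracking walk, remove the longest initial run of heavy darts. From what is left, remove the longest final run of darts with heavy reversals. The remainder is counted by some $M_k$. So, entrywise,
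\begin{equation}\label{eq:decomp}
A^{(\ell)}\leq\sum_{i+k+j=\ell}H^iM_k(H^{\top})^j .
\end{equation}
Let $R=\mathrm{diag}(\sqrt r)$ and $w(e)=\sqrt{u(e)u(\bar e)}$. We have $Bu\leq u/t$, and $e\to f$ if and only if $\bar f\to\bar e$. These give $R^{-1}BRw\leq w/t$ and $(R^{-1}BR)^\top w\leq w/t$. By the Schur test, $\|R^{-1}BR\|\leq1/t$. Consequently, the submatrix of $B^{k-1}=R(R^{-1}BR)^{k-1}R^{-1}$ with rows in $\{r\leq1/t\}$ and columns in $\{r\geq t\}$ has norm at most $t^{-k}$. We obtain $M_k$ by multiplying it on both sides by incidence matrices of norm at most $\sqrt d$. Hence
\begin{equation}\label{eq:Mk}
\|M_k\|\leq dt^{-k},\qquad k\geq0.
\end{equation}
Now (\ref{eq:geom}), (\ref{eq:decomp}) and (\ref{eq:Mk}) give $\|N_{t'}\|\leq CT^\beta\sum_k(t'/t)^k$, which is (\ref{eq:nb1}).

\step{Bounds at the squared parameter}
We show next that for all $x,y$,
\begin{equation}\label{eq:t2}
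N_{t^2}(x,y)\leq C,\qquad\sum_yN_{t^2}(x,y)\leq CT^\beta .
\end{equation}
By the structure of the rows of $H^i$, each entry of $H^iM_k(H^\top)^j$ is at most $dt^{-k}$. This gives the first bound. For the same reason, the $x$-th row of $A^{(\ell)}$ has Euclidean norm at most
\[
\sum_{i+k+j=\ell}dt^{-k}\sqrt{2\nu_j}\leq dt^{-\ell}\sum_{i,j\geq0}t^{i+j}\sqrt{2\nu_j}\leq Ct^{-\ell}T^{\beta/2}.
\]
The sum of that row is therefore at most $Ct^{-\ell}T^{(1+\beta)/2}$. It is also at most $2q^\ell$. We use the latter bound for $\ell\leq\ell_0:=\log T/\log q$, and the former for $\ell>\ell_0$. Since $(qt^2)^{\ell_0}=T^\beta$ and $t^{\ell_0}=T^{(\beta-1)/2}$, the second bound in (\ref{eq:t2}) follows.

Set $N^\circ(y)=N_t(y,y)-1$. A non-backtracking walk of positive length from $y$ to $y$ consists of a walk from $y$ to some $v$, a cyclically non-backtracking closed walk at $v$, and the reversal of the first walk. The total weight of the closed walks, over all $v$, is $\Psi$. So (\ref{eq:t2}) yields
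\begin{equation}\label{eq:diag}
N^\circ(y)\leq C\Psi,\qquad\sum_yN^\circ(y)\leq CT^\beta\Psi .
\end{equation}

\step{Adding an edge}
We claim that for $x\neq y$,
\begin{equation}\label{claim:bubble}
N_t(x,y)^2\leq N_t(x,x)\left(N^\circ(y)+N_{t^2}(x,y)\right).
\end{equation}
Assume this for now. Let $B'$ be the non-backtracking matrix of $F+xy$. Taking the Schur complement on the two new darts,
\[
\det(I-tB')=\det(I-tB)\det(I-Q_y),\qquad Q_y=t\begin{pmatrix}N_t(x,y)&N^\circ(y)\\N^\circ(x)&N_t(x,y)\end{pmatrix}.
\]
Suppose that $\rho(Q_y)\leq1/2$. The entries of $Q_y$ increase with $t$, so $\det(I-sB')>0$ for all $s\in[0,t]$. Hence $t\rho(B')<1$, and
\[
Z_{F+xy}(t)-Z_F(t)=-\log\det(I-Q_y)\leq4\rho(Q_y).
\]
If instead $\rho(Q_y)>1/2$, then $1\leq4\rho(Q_y)$. In both cases the summand in (\ref{eq:nb2}) is at most
\[
16\rho(Q_y)^2\leq32\left(N_t(x,y)^2+N^\circ(x)N^\circ(y)\right).
\]
Summing over $y$ with (\ref{eq:t2}), (\ref{eq:diag}) and (\ref{claim:bubble}) gives (\ref{eq:nb2}).

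\step{Proof of (\ref{claim:bubble})}
We may assume that $F$ is connected. Let $\Lambda$ be the diagonal matrix with entries $1+t^2(\deg v-1)$. The recursion for the matrices $A^{(\ell)}$ gives the classical identity $(\Lambda-tA^{(1)})N_t=(1-t^2)I$. Set $P=t\Lambda^{-1}A^{(1)}$. The positive vector $N_t\one$ satisfies $PN_t\one<N_t\one$ entrywise. So $\rho(P)<1$, and $N_t=(1-t^2)\sum_{k\geq0}P^k\Lambda^{-1}$. Give each ordinary walk the product of the entries of $P$ along it as weight. Then $N_t(y,x)/N_t(x,x)$ is the total weight of the walks from $y$ that end at their first visit to $x$.

Lift these walks to the universal covering tree of $F$, starting from a fixed lift $\tilde y$ of $y$. For each lift $\tilde x$ of $x$, let $a(\tilde x)$ be the total weight of those that end at $\tilde x$. For every vertex $\tilde v$ of the tree, the function $f=t^{\dist(\cdot,\tilde v)}$ satisfies $Pf\leq f$ for the lifted kernel, with equality away from $\tilde v$. Iterating this inequality until the first visit to a lift of $x$, we obtain
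\begin{equation}\label{eq:super}
\sum_{\tilde x}a(\tilde x)\,t^{\dist(\tilde x,\tilde v)}\leq t^{\dist(\tilde y,\tilde v)} .
\end{equation}
In particular $a(\tilde x)\leq t^{\dist(\tilde y,\tilde x)}$. For each $\tilde x$, $N_t(x,y)$ is the sum of $t^{\dist(\tilde x,\tilde v)}$ over the lifts $\tilde v$ of $y$. We apply (\ref{eq:super}) to the lifts $\tilde v\neq\tilde y$, and the bound on $a$ to $\tilde v=\tilde y$. This gives
\begin{multline*}
\frac{N_t(x,y)^2}{N_t(x,x)}=\sum_{\tilde v}\sum_{\tilde x}a(\tilde x)\,t^{\dist(\tilde x,\tilde v)}\\
\leq\sum_{\tilde v\neq\tilde y}t^{\dist(\tilde y,\tilde v)}+\sum_{\tilde x}t^{2\dist(\tilde y,\tilde x)}=N^\circ(y)+N_{t^2}(x,y),
\end{multline*}
as claimed. \qed

\subsection{Proof of Lemma \ref{lem:sound}}\label{sec:proof:sound}
We may assume that $m$ is large. In the real experiment, the state of the algorithm is a vector-valued function of the random input, and a query $\sO_h$ acts by multiplication. After $k$ queries, the coordinates of this function lie in the span $\mathcal F_k$ of the indicators $1_D$, $|D|\leq k$, where $1_D$ indicates that the input contains $D$. We use the $L^2$ norm of the input distribution. We construct linear maps $\Xi$ and $\Xi_h$ from $\mathcal F_T$ to $\mathcal K$ such that $\Xi1=\ket\emptyset$, $\sL_h\Xi_h=\Xi_h\sO_h$ on $\mathcal F_{T-1}$, and
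\begin{equation}\label{claim:Xi}
\left|\|\Xi f\|^2-\|f\|^2\right|\leq\frac{C\|f\|^2}{\sqrt m},\qquad\|\sR_h^p\Xi f-\Xi_hf\|\leq\frac{C\|f\|}{\sqrt m}.
\end{equation}
This implies the lemma. Indeed,
\[
\sR_h^p\sL_h\sR_h^p\Xi-\Xi\sO_h=\sR_h^p\sL_h(\sR_h^p\Xi-\Xi_h)+\sR_h^p(\Xi_h-\sR_h^p\Xi)\sO_h .
\]
So the final compressed state is within $CT/\sqrt m$ of the image under $\Xi$ of the final real state, and $\Xi$ changes the acceptance probability by at most $C/\sqrt m$.

The matchings are independent and their number depends only on $d$. Taking tensor products, it suffices to treat a single matching between two sets of size $m$. A port is then a vertex $x$. Given $\Xi$ for all sizes, we define
\[
\Xi_xf=\sum_{e\text{ at }x}\sqrt{\PP(e)}\;\ket e\sqcup\Xi'(f|_e).
\]
Here $f|_e$ is the restriction of $f$ to the inputs that contain $e$, a prime refers to the matching on the remaining vertices, and $\ket e\sqcup\ket D=\ket{D+e}$. The identity $\sL_x\Xi_x=\Xi_x\sO_x$ is then immediate. We first treat a matching without signs, for degrees $k\leq2\sqrt m$.

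\step{Step 1: levels}
Let $P_k$ be the projection on $\mathcal F_k\ominus\mathcal F_{k-1}$. On functions of the partial matchings with $k$ edges, define $J_kc=\sqrt{(m)_k}\sum_Dc(D)1_D$. Its range is $\mathcal F_k$. We set
\[
\Xi f=\bigoplus_kJ_k^*P_kf .
\]
For $|D|=k-1$ and a vertex $v$ free in $D$, write $\partial c(D,v)=\sum_{e\text{ at }v}c(D+e)$. Call $c$ \emph{harmonic} if $\partial c=0$, and let $\Pi$ be the projection on the harmonic functions. We have $\sum_{e\text{ at }v}1_{D+e}=1_D$. Hence $J_k^*P_kf$ is harmonic, and $J_k(I-\Pi)$ has its range in $\mathcal F_{k-1}$.

Let $c$ be harmonic, let $E\subseteq D$ be partial matchings with $|D|\leq k$, and set $j=k-|E|$. Write $V(D)$ for the set of endpoints of $D$. Then
\begin{equation}\label{eq:flip}
\sum_{M:\;V(M)\cap V(D)=\emptyset}c(E\cup M)=\sum_{M:\;V(M)\subseteq V(D\setminus E)}c(E\cup M),
\end{equation}
where $M$ ranges over partial matchings with $j$ edges. To see this, view $c(E\cup M)$ as a function of the $2j$ endpoints of $M$, extended by zero when they repeat or meet $V(E)$. Its sum over any one coordinate vanishes. So the sum over one coordinate outside $V(D)$ is the opposite of the sum inside $V(D)$. Applying this to the $2j$ coordinates gives (\ref{eq:flip}).

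We now expand $\ip{1_D}{J_kc}$, and group the terms $c(D')$ according to $E=D\cap D'$. If $|D|=k-1$, the right side of (\ref{eq:flip}) is an empty sum. So $J_kc\perp\mathcal F_{k-1}$, and therefore $P_kJ_k=J_k\Pi$. If $|D|=k$, we get
\[
J_k^*J_kc=c+\sum_{j=1}^k\frac{S_jc}{(m-k)_j},
\]
where $S_jc(D)$ is the sum of $c$ over all ways of choosing $j$ edges of $D$ and rematching their endpoints. The matrix $S_j$ is symmetric and non-negative, with row sums $(k)_j$. Hence
\begin{equation}\label{eq:gram}
\|J_k^*J_kc-c\|\leq\frac{Ck}m\|c\|\qquad\mbox{for harmonic }c.
\end{equation}
Every $f$ in the range of $P_k$ is $J_kc$ for a harmonic $c$. So (\ref{eq:gram}) gives the first part of (\ref{claim:Xi}).

\step{Step 2: distance to the harmonic functions}
We show that for all $c$,
\begin{equation}\label{eq:gap}
\|c-\Pi c\|^2\leq\frac Cm\|\partial c\|^2 .
\end{equation}
We use the usual argument of squaring a sum of projections. View $c$ as a function of the $2k$ endpoints, which are distinct on each side. Let $Y_i$ be the projection that averages over the $i$-th endpoint given the others, and let $Y=\sum_iY_i$. For endpoints on opposite sides, $Y_i$ and $Y_j$ commute, so $Y_iY_j\geq0$. Two endpoints on the same side are, given the others, two draws without replacement from $m-k+2$ points. Their maximal correlation is $\delta=1/(m-k+1)$. So the non-zero eigenvalues of $Y_i+Y_j$ are at least $1-\delta$, that is, $Y_iY_j+Y_jY_i\geq-\delta(Y_i+Y_j)$. Summing, $Y^2\geq(1-(k-1)\delta)Y\geq Y/2$. On functions of partial matchings, the quadratic form of $Y$ is $\delta\|\partial c\|^2$. This proves (\ref{eq:gap}).

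\step{Step 3: one query}
Let $f=J_kc$ with $c$ harmonic, and set $\tilde c=\Xi f=J_k^*J_kc$. Write $c^y$ for the restriction of $c$ to the partial matchings that avoid $x$ and $y$. Since $\tilde c$ is harmonic, the reflection $\sR_x$ fixes the part of $\tilde c$ in which $x$ is matched. Thus
\begin{equation}\label{eq:RXi}
\sR_x\Xi f=\sum_y\ket{xy}\sqcup\left(\tilde c(\cdot+xy)+\frac{\tilde c^{\,y}}{\sqrt{m-k}}\right).
\end{equation}
On the other hand, $\ip{1_D}{f|_{xy}}'=m\ip{1_{D+xy}}f$. So $f|_{xy}\in\mathcal F'_k$ is orthogonal to $\mathcal F'_{k-2}$, and the level $k-1$ component of $\Xi'(f|_{xy})$ is $\sqrt m\,\tilde c(\cdot+xy)$. Moreover, $f|_{xy}$ equals $\sqrt{m/(m-k)}\,J'_kc^y$ modulo $\mathcal F'_{k-1}$. Therefore
\begin{equation}\label{eq:Xix}
\Xi_xf=\sum_y\ket{xy}\sqcup\left(\tilde c(\cdot+xy)+\frac{J_k'^*J_k'\Pi'c^y}{\sqrt{m-k}}\right).
\end{equation}
By (\ref{eq:gram}) and (\ref{eq:gap}), the squared distance between (\ref{eq:RXi}) and (\ref{eq:Xix}) is at most
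\[
\frac{Ck^2}{m^2}\|c\|^2+\frac C{m^2}\sum_y\|\partial'c^y\|^2 .
\]
As $c$ is harmonic, $\partial'c^y(D,v)$ equals $-c(D+vy)$ if $v$ is on the side of $x$, and $-c(D+xv)$ otherwise. Hence $\sum_y\|\partial'c^y\|^2\leq(k+m)\|c\|^2$, and the squared distance is at most $C\|f\|^2/m$. The difference is supported on databases with $k+1$ edges, so the errors from different levels are orthogonal. This gives the second part of (\ref{claim:Xi}).

\step{Step 4: signs}
For each possible edge $e$, let $\{1,\chi_e\}$ be an orthonormal basis of the functions of its sign under $p(e,\cdot)$. Every $f\in\mathcal F_T$ has a unique expansion
\[
f=\sum_E\sqrt{(m)_{|E|}}\;1_E\Big(\prod_{e\in E}\chi_e\Big)f_E,\qquad\|f\|^2=\sum_E\|f_E\|^2.
\]
Here $E$ ranges over unsigned partial matchings with at most $T$ edges, and $f_E$ is a function, of degree at most $T-|E|$, of the unsigned matching outside $V(E)$. In $\mathcal K$, we use for the sign of each edge $e$ the orthonormal basis $\sqrt{p(e,\cdot)}$, $\sqrt{p(e,\cdot)}\chi_e$. Let $E$ be the set of edges that carry the second vector. This decomposes $\mathcal K$ as the orthogonal sum over $E$ of the unsigned database spaces outside $V(E)$. We define $\Xi$ as the direct sum of the unsigned maps, applied to the functions $f_E$.

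On a summand with $x\in V(E)$, the reflection $\sR_x^p$ is the identity. Also $\Xi_x=\Xi$ there, because $(m)_{|E|}=m\,(m-1)_{|E|-1}$. On a summand with $x\notin V(E)$, both $\sR_x^p$ and $\Xi_x$ are the unsigned operators for the size $m-|E|$. For $\sR_x^p$ this is clear from (\ref{def:R}), and for $\Xi_x$ it follows from $(m)_{|E|}/m=(m-1)_{|E|}/(m-|E|)$. Since $m-|E|\geq m/2$ and $T\leq2\sqrt{m-|E|}$, (\ref{claim:Xi}) follows from the unsigned case. \qed

\subsection{Proof of Proposition \ref{prop:repair}}\label{sec:proof:repair}
Say that a graph has the property $\mathcal P(z,S)$ if there is a vector $w$ such that $\ip f{Af}\leq z\|f\|^2+\ip fw^2$ for all real $f$ vanishing on $S$. By the min--max principle, $\mathcal P(z,\emptyset)$ implies $\lambda_2\leq z$. Set $\delta=(\lambda'-z_0)/3$, and fix an integer $L$ with $2d/L^2\leq\delta$. We use the following two facts.

(a) Let $G_1,G_2$ be $d$-regular graphs on the same vertices, and let $X$ contain the endpoints of all the edges in which they differ. Suppose that $G_1$ has $\mathcal P(z,S)$, and that the vertices within distance $L$ of $X$ induce in $G_2$ a subgraph of norm at most $z$. Then $G_2$ has $\mathcal P(z+\delta,S\setminus X)$.

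This is the IMS localization argument. The distance to $X$ is the same in both graphs. Let $\vartheta=\frac\pi2\min(1,\dist(\cdot,X)/L)$, $f_1=f\sin\vartheta$ and $f_2=f\cos\vartheta$. With $A_2$ the adjacency matrix of $G_2$,
\[
\ip f{A_2f}-\sum_{i=1}^2\ip{f_i}{A_2f_i}=\sum_{u,v}A_2(u,v)\left(1-\cos(\vartheta_u-\vartheta_v)\right)f_uf_v\leq\delta\|f\|^2 .
\]
If $f$ vanishes on $S\setminus X$, then $f_1$ vanishes on $S\cup X$, and its term is bounded using $G_1$. The term of $f_2$ is at most $z\|f_2\|^2$. This proves (a), with the vector $w\sin\vartheta$.

(b) If a graph has a locally injective homomorphism to a finite graph of norm at most $z$, then its norm is at most $z$. Indeed, a positive vector $h$ with $Ah\leq zh$ pulls back to another such vector.

Note also that by (\ref{eq:offS}), $\|A_U\|\leq z_0+\delta$ for every set $U$ of at most $\delta n/d$ vertices that is disjoint from $S$. Set $R=L+1$, and let $S_1$ be the set of vertices within distance $R$ of $S$. Let $E_1$ be the set of edges with an endpoint in $S_1$, so that $|E_1|\leq C\gamma n$. Constants below depend only on $d$ and $R$.

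\step{Step 1: creating tree-like sites}
If $\gamma$ is small and $n$ is large, there are at least $n/C$ vertices at distance more than $10R$ from $S$ and from each other. By the pigeonhole principle, after increasing $C$, we may assume that their balls of radius $2R$ induce copies of a single rooted graph $O$. Let $O_0\subseteq O$ be the subgraph induced by the ball of radius $R$. Since free groups are residually finite, $O_0$ has a $K$-fold cover of girth greater than $2R+1$, for some $K\leq C$.

For small $\gamma$ we can form $|E_1|$ disjoint groups of $K$ copies of $O$. In each group, replace the edges of the $K$ copies of $O_0$ by the edges of this cover, on the same vertices. We get a $d$-regular graph $G'$ in which each group induces a $K$-fold cover of $O$. By (b) this cover has norm at most $z_0+\delta$. We apply (a), with $X$ the union of the copies of $O_0$ used, and conclude that $G'$ has $\mathcal P(z_0+2\delta,S)$.

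In each group choose one copy $a$ of the root, and a neighbor $b$ of $a$. The ball of radius $R$ around $a$ lies in the cover of $O_0$, so it induces a tree. We call the edge $ab$ the site of the group.

\step{Step 2: switching}
Assign a different site $ab$ to each edge $uv\in E_1$, and replace the edges $uv,ab$ by $ua,vb$. The resulting graph $G''$ is simple and $d$-regular. Let $X\supseteq S$ be the set of endpoints of these edges, and let $U$ be the set of vertices within distance $2R$ of $S$ in $G$. A vertex within distance $L$ of $X$ lies in $U$, or in one of the two trees of depth $L$ rooted at the ends of a deleted site.

Consider the subgraph of $G''$ induced by $U$ and these trees. Each vertex of $S_1$ is joined to $d$ of the trees and to nothing else. Its component is therefore a tree, of norm at most $2\sqrt q\leq z_0$. The rest is $G[U\setminus S_1]$, with a pendant tree in place of each edge $uv$ such that $u\notin S_1$ and $v\in S_1$. Map this pendant tree into $G$ along the non-backtracking walks of length at most $R$ that begin with $uv$. Since $\dist(u,S)=R+1$ and $\dist(v,S)=R$, these walks stay in $U\setminus S$. We obtain a locally injective homomorphism to $G[U\setminus S]$, whose norm is at most $z_0+\delta$ when $\gamma$ is small.

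By (b) and (a), $G''$ has $\mathcal P(z_0+3\delta,\emptyset)$, and so $\lambda_2(G'')\leq\lambda'$. The two steps change at most $C|E_1|\leq C\gamma n$ edges, which is at most $\epsilon dn$ for small $\gamma$. \qed

\begin{thebibliography}{99}

\bibitem{AW23} N. Alon and F. Wei. The limit points of the top and bottom eigenvalues of regular graphs. arXiv:2304.01281, 2023.

\bibitem{ACL11} A. Ambainis, A. M. Childs and Y.-K. Liu. Quantum property testing for bounded-degree graphs. In \emph{RANDOM}, 2011. arXiv:1012.3174.

\bibitem{ACL06} R. Andersen, F. Chung and K. Lang. Local graph partitioning using PageRank vectors. In \emph{FOCS}, 2006.

\bibitem{Apers20} S. Apers. Expansion testing using quantum fast-forwarding and seed sets. \emph{Quantum} 4, 2020. arXiv:1907.02369.

\bibitem{AS19} S. Apers and A. Sarlette. Quantum fast-forwarding: Markov chains and graph property testing. \emph{Quantum Inf. Comput.} 19, 2019.

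\bibitem{Atchade21} Y. F. Atchad\'e. Approximate spectral gaps for Markov chain mixing times in high dimensions. \emph{SIAM J. Math. Data Sci.} 3, 2021.

\bibitem{Bordenave20} C. Bordenave. A new proof of Friedman's second eigenvalue theorem and its extension to random lifts. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53, 2020.

\bibitem{BHMT02} G. Brassard, P. H{\o}yer, M. Mosca and A. Tapp. Quantum amplitude amplification and estimation. \emph{Contemp. Math.} 305, 2002.

\bibitem{CM26} J. Carolan and C. Majenz. Compressed permutation oracles revisited. arXiv:2609.28469, 2026.

\bibitem{CKKMP18} A. Chiplunkar, M. Kapralov, S. Khanna, A. Mousavifar and Y. Peres. Testing graph clusterability: algorithms and lower bounds. In \emph{FOCS}, 2018. arXiv:1808.04807.

\bibitem{CGZ26} A. Cornelissen, A. S. Gilani and X. Zhou. A quantum lower bound for triangle finding. arXiv:2611.06751, 2026.

\bibitem{CS10} A. Czumaj and C. Sohler. Testing expansion in bounded-degree graphs. \emph{Combin. Probab. Comput.} 19, 2010.

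\bibitem{Fisher67} M. E. Fisher. Critical temperatures of anisotropic Ising lattices. II. General upper bounds. \emph{Phys. Rev.} 162, 1967.

\bibitem{GSLW19} A. Gily\'en, Y. Su, G. H. Low and N. Wiebe. Quantum singular value transformation and beyond: exponential improvements for quantum matrix arithmetics. In \emph{STOC}, 2019.

\bibitem{Ginibre70} J. Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.} 16, 1970.

\bibitem{GR00} O. Goldreich and D. Ron. On testing expansion in bounded-degree graphs. ECCC TR00-020, 2000.

\bibitem{GR02} O. Goldreich and D. Ron. Property testing in bounded degree graphs. \emph{Algorithmica} 32, 2002.

\bibitem{KS11} S. Kale and C. Seshadhri. An expansion tester for bounded degree graphs. \emph{SIAM J. Comput.} 40, 2011.

\bibitem{KSS26} C. Kayal, S. Sen and D. Szab\'o. Near-optimal quantum query lower bounds on bipartiteness and expansion testing in the bounded-degree graph model. arXiv:2610.01752, 2026.

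\bibitem{LS93} L. Lov\'asz and M. Simonovits. Random walks in a convex body and an improved volume algorithm. \emph{Random Structures Algorithms} 4, 1993.

\bibitem{MOP20} S. Mohanty, R. O'Donnell and P. Paredes. Explicit near-Ramanujan graphs of every degree. In \emph{STOC}, 2020. arXiv:1909.06988.

\bibitem{NS10} A. Nachmias and A. Shapira. Testing the expansion of a graph. \emph{Inform. and Comput.} 208, 2010.

\bibitem{Paredes21} P. Paredes. Spectrum preserving short cycle removal on regular graphs. arXiv:2002.07211, 2020.

\bibitem{Rosmanis21} A. Rosmanis. Tight bounds for inverting permutations via compressed oracle arguments. arXiv:2103.08975, 2021.

\bibitem{Zhandry19} M. Zhandry. How to record quantum queries, and applications to quantum indifferentiability. In \emph{CRYPTO}, 2019.

\end{thebibliography}

\end{document}
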